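\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Mumford's criterion for foliations along a curve]
{Mumford's criterion for foliations along a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cF$ be a foliation on a smooth complex projective variety $X$, and let
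$\nu:C\to X$ be a morphism from a smooth projective curve whose image meets the
regular locus of $\cF$. We prove that if no positive tensor power of
$(\nu^*\cF)^\vee$ has a nonzero section, then the leaves meeting $\nu(C)$ are
algebraic. Granting the existence of good minimal models, the general such leaf
is rationally connected. This extends the theorem of Bogomolov--McQuillan and
Bost from ample bundles to a class containing many bundles of degree zero, and
this class is the largest possible one that is closed under direct powers. The
proof compares the height of a Wronskian with the N\'eron--Tate height on the
Jacobian of $C$.
\end{abstract}

\maketitle

\section{Introduction}

Unless another ground field is named, varieties are defined over $\mathbb C$.

Rational connectedness of a smooth projective variety $X$ can be approached
through positivity or through the absence of tensors:
\begin{itemize}
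\item[(i)] if $T_X$ is ample on some curve, then $X$ is rationally connected
(a special case of \cite{BM16,KST07});
\item[(ii)] Mumford's conjecture asserts that $X$ is rationally connected as soon
as $H^0(X,\Omega_X^{\otimes m})=0$ for all $m>0$; it follows from nonvanishing
by \cite{GHS03,BDPP13}.
\end{itemize}

For a foliation $\cF\subseteq T_X$ there is an earlier difficulty, since the
leaves need not be algebraic. The following is known.
\begin{itemize}
\item If $\cF$ is regular and ample along a curve $C$, then the leaves meeting
$C$ are algebraic, by Bogomolov--McQuillan \cite{BM16} and Bost \cite{Bos01}, and
the general one is rationally connected \cite{BM16,KST07}. These results build on
work of Hartshorne \cite{Har68} and Miyaoka \cite{Miy87}.
\item Campana and P\u aun \cite{CP19} replace $C$ by a movable class for which
$\cF$ has positive minimal slope. Druel \cite{Dru18} obtains algebraicity when
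$\cF^\vee$ is not pseudo-effective.
\item In slope zero, algebraicity has been obtained from Bost's arithmetic
criterion \cite{Bos01}. It requires $\cF$ to be closed under $p$-th powers
modulo almost every prime, and the leaf to satisfy a Liouville condition. For
codimension one foliations with canonical singularities and $K_{\cF}\equiv0$,
the class $K_{\cF}$ is torsion \cite{LPT18,Dru21}.
\item The literal analogue of (ii) is false. Hilbert modular foliations on
surfaces have no pluricanonical sections, while their general leaves are
transcendental; see \cite[Chapter~9]{Bru15}.
\end{itemize}

These results leave open whether the analogue of (ii) becomes true when tensors
are taken on a curve. We say that a vector bundle $\cV$ on a smooth projective
curve $C$ satisfies \emph{Mumford's condition} if
\begin{equation}\tag{M}\label{eq:M}
H^0(C,\cV^{\otimes m})=0\qquad\text{for every }m>0.
\end{equation}
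The dual of an ample bundle satisfies \eqref{eq:M}. So does a non-torsion line
bundle of degree zero.

\begin{ques}\label{q:1}
Suppose that $\cF^\vee$ satisfies \eqref{eq:M} along a curve $C$. Are the leaves
meeting $C$ algebraic?
\end{ques}

\begin{ques}\label{q:2}
If so, is the general one rationally connected?
\end{ques}

Our main theorem gives a positive answer to Question~\ref{q:1}, in every rank and
dimension. The curve may be rigid, and it may pass through singular points of
$\cF$.

\begin{thm}\label{thm:alg}
Let $\cF$ be a foliation of rank $r>0$ on a smooth projective variety $X$, with
regular locus $X^\circ$. Let $\nu:C\to X$ be a morphism from a smooth projective
curve. Suppose that
\begin{itemize}
\item $\nu(C)$ meets $X^\circ$, and
\item the vector bundle $\cV=(\nu^*\cF)^\vee$ satisfies \eqref{eq:M}.
\end{itemize}
Then the leaf of $\cF$ through each point of $\nu(C)\cap X^\circ$ is algebraic.
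\end{thm}

Question~\ref{q:2} then reduces to the minimal model program.

\begin{thm}\label{thm:rc}
In the setting of Theorem~\ref{thm:alg}, assume that every non-uniruled smooth
projective variety of dimension at most $r$ has a good minimal model. Then, for
general $c\in C$, the Zariski closure of the leaf through $\nu(c)$ is rationally
connected.
\end{thm}

The extra assumption is classical for $r\le3$. For arbitrary $r$ it follows from
the nonvanishing and abundance theorems of the preprint \cite{OAI26}, combined
with \cite{BDPP13,Has18}. Theorem~\ref{thm:alg} does not depend on it.

The simplest case not covered by ampleness is the following.

\begin{cor}\label{cor:stable}
Let $\cF$ be a foliation on a smooth projective variety $X$, and let
$\nu:C\to X$ be a morphism from a smooth projective curve whose image meets
$X^\circ$. If $(\nu^*\cF)^\vee$ is stable of degree zero and its determinant is
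not torsion, then the leaves through the points of $\nu(C)\cap X^\circ$ are
algebraic. If moreover $\cF$ has rank one, their closures are rational curves.
\end{cor}

\textbf{Strategy of the proof}.
Fix an ample divisor $B$ on $C$. If the leaves are transcendental, a Wronskian
along them gives nonzero sections
\[
s\in H^0\bigl(C,\cV^{\otimes n}(eB)\bigr)
\]
with $n\ge e^{1+\varepsilon}$ and $e$ arbitrarily large. When $\cV^\vee$ is ample
there are no such sections, and this is the classical argument. When $\cV$ has
degree zero, Riemann--Roch supplies them in abundance.

We therefore measure their arithmetic size. All the data are defined over a
finitely generated field, so $s$ has a height. Since $s$ is obtained by
differentiating $n$ times along algebraic vector fields, its height is
$O(n\log n)$. On the other hand, we show in Proposition~\ref{prop:lower} that
under \eqref{eq:M} every such section has height at least of order $n^2/e$. For a
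line bundle $\cV$ of degree zero the reason is that the divisor of $s$ has
$O(e)$ points, and their sum in the Jacobian has N\'eron--Tate height of order
$n^2$. Higher rank is reduced to determinants of subbundles by invariant theory.
The two estimates are incompatible.

Estimating heights of jets along a leaf is the method of \cite{Bos01}. There the
factorials arising from differentiation are controlled by the hypothesis on
$p$-th powers. Here they are absorbed by the quadratic growth of the
N\'eron--Tate height, and no hypothesis on reductions modulo $p$ is needed.

\begin{examp}\label{ex:sharp}
Condition \eqref{eq:M} is sharp in the following sense. Let $\cV$ be a vector
bundle on $C$ with a nonzero section $s\in H^0(C,\cV^{\otimes m})$. Regard $s$ as
a fiberwise multilinear function on the total space $T$ of
$(\cV^\vee)^{\oplus m}$. On $T\times\mathbb G_m$, with coordinate $u$ on the
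second factor, consider the vector fields that are vertical over $C$ and
annihilated by $du/u-ds$. They form a regular foliation $\cF$, isomorphic to the
pullback of $T_{T/C}$, and we extend it to a smooth projective compactification.
Along the curve $\{\text{zero section}\}\times\{1\}$ we have
$\cF^\vee\cong\cV^{\oplus m}$. The leaf through the point over $c\in C$ is the
graph $u=\exp(s_c)$, which is transcendental whenever $s_c\ne0$.

Since \eqref{eq:M} passes to direct powers, Theorem~\ref{thm:alg} gives an
equivalence: $\cV$ satisfies \eqref{eq:M} if and only if, for every $m>0$, an
isomorphism $(\nu^*\cF)^\vee\cong\cV^{\oplus m}$ forces the leaves meeting
$\nu(C)$ to be algebraic.
\end{examp}

\begin{examp}\label{ex:formal}
In the ample case, algebraicity holds for every smooth formal subscheme of a
projective variety containing $C$ with the given normal bundle
\cite{Har68,Bos01}. Under \eqref{eq:M} this is false. Let $\mathcal P$ be a
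non-torsion line bundle of degree zero, and suppose that $\deg B\ge g(C)$.
Choose nonzero sections $s_n\in H^0(C,\mathcal P^{-n}(B))$, $n\ge1$, whose norms
decrease faster than exponentially. The graph of
$v\mapsto\sum_ns_n(v^{\otimes n})$ is an analytic surface in the total space of
$\mathcal P\oplus\cO_C(B)$. It contains $C$ with normal bundle $\mathcal P$, and
it is Zariski dense. A proof of Theorem~\ref{thm:alg} must therefore use that the
leaves solve an algebraic differential equation.
\end{examp}

\subsection{Further remarks and questions.}
Our hypothesis concerns all of $\cF$ along $C$, and our proof needs a model over
a finitely generated field. We do not settle the following two extensions.

\begin{ques}
(1) Suppose that $\cF$ is regular along $\nu(C)$, and that only some nonzero
quotient bundle of $(\nu^*\cF)^\vee$ satisfies \eqref{eq:M}. Is there a rational
curve tangent to $\cF$ through every point of $\nu(C)$?

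(2) Does Theorem~\ref{thm:alg} have an analogue on compact K\"ahler manifolds?
\end{ques}

\section{Notation and conventions}

\begin{itemize}
\item All fields have characteristic zero. Varieties and curves are geometrically
integral. A subbundle is a locally free subsheaf with locally free quotient.

\item A foliation on a smooth variety $X$ is a saturated subsheaf
$\cF\subseteq T_X$ closed under the Lie bracket. Its regular locus $X^\circ$ is
the open set on which it is a subbundle. A leaf is algebraic if its Zariski
closure has dimension $r=\operatorname{rank}\cF$. A closed subscheme is invariant
if its ideal is stable under the local sections of $\cF$.

\item Let $X$ and $\cF$ be defined over a field $k$, let $K\supseteq k$ be a
field, and let $x\in X^\circ(K)$. We denote by $\widehat L_x$ the formal leaf
through $x$ in $X_K$. Its ring of functions is $K[[t_1,\dots,t_r]]$. A function
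$g$ vanishes to order at least $j$ on $\widehat L_x$ if and only if
\[
(\zeta_1\cdots\zeta_i\,g)(x)=0
\]
for all $i<j$ and all local sections $\zeta_1,\dots,\zeta_i$ of $\cF$. In that
case $(\zeta_1\cdots\zeta_j\,g)(x)$ is a symmetric multilinear function of
$\zeta_1(x),\dots,\zeta_j(x)$, called the leading form of $g$ in degree $j$.

\item We write $Y_x\subseteq X_K$ for the Zariski closure of $\widehat L_x$. By
the preceding description, $Y_x$ is the smallest invariant closed subscheme
containing $x$, and its formation commutes with extensions of $K$. It is
geometrically integral of dimension at least $r$.

\item For a nonzero polynomial $G\in\mathbb Z[y_1,\dots,y_b]$, let $\mathrm m(G)$
be its logarithmic Mahler measure, that is, the mean of $\log|G|$ on
$(S^1)^b$. We have $\mathrm m(G)\ge0$, and only finitely many $G$ have bounded
degree and bounded Mahler measure.

\item The notation $A\ll A'$ means $A\le cA'$, where $c>0$ depends only on data
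that have been fixed. In particular, $c$ is independent of the integers
$n,e,m,D$, of the real parameter $t$, and of the section or effective divisor
under consideration.
\end{itemize}

\section{Tensors and heights}

\subsection{From tensors to subbundles}

The next statement is a form of the instability theory of Kempf \cite{Kem78} and
Ness \cite{Nes84}. The use of that theory to control tensor products is due to
Ramanan--Ramanathan \cite{RR84}, and was carried over to heights by Chen
\cite{Che09}. We need a version in which the maps involved are explicit.

\begin{prop}\label{prop:cov}
Let $V$ be a finite-dimensional vector space over a field $K$, and let
$0\ne s\in V^{\otimes n}$ with $n>0$. Then there exist an integer $m>0$, a
permutation $\sigma\in\mathfrak S_{mn}$ and positive integers $d_1,\dots,d_l$
with sum $mn$ such that the natural projection
$\pi:V^{\otimes mn}\to\bigotimes_{j=1}^l\bigwedge^{d_j}V$ satisfies
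\[
\pi\sigma(s^{\otimes m})=u_1\otimes\cdots\otimes u_l,
\]
where each $u_j\in\bigwedge^{d_j}V$ is nonzero and decomposable.
\end{prop}

\begin{proof}
The conclusion says that a $K$-rational vector is nonzero and lies in the cone
over a product of Grassmannians. We may thus assume that $K$ is algebraically
closed. Put $G=\mathrm{GL}(V)$, and write $S_\lambda$ for the irreducible
representation with highest weight $\lambda$. Let $R_m\subseteq V^{\otimes mn}$
be the $G$-module generated by $s^{\otimes m}$.

The homogeneous coordinate ring of the closure of the orbit of $[s]$ is
$\bigoplus_mR_m^\vee$. Its invariants under a maximal unipotent subgroup form a
finitely generated domain \cite[Theorem~9.4]{Gro97}. Hence the pairs
$(m,\lambda)$ for which $S_\lambda$ occurs in $R_m$ form a finitely generated
monoid, and the vectors $\lambda/m$ with $m>0$ are exactly the rational points of
a rational polytope. The point of this polytope nearest to the origin, for the
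standard Euclidean norm, is rational. We can therefore choose such a pair
$(m,\lambda)$ with $\|\lambda\|/m$ minimal.

Let $d_1,\dots,d_l$ be the lengths of the columns of $\lambda$, and set
$T=\bigotimes_j\bigwedge^{d_j}V$. Then $S_\lambda$ occurs once in $T$. Every
other constituent $S_\mu$ has $\mu<\lambda$ in the dominance order, so that
$\|\mu\|<\|\lambda\|$. Since $S_\lambda$ occurs in $R_m$, some equivariant map
$V^{\otimes mn}\to T$ does not kill $s^{\otimes m}$. By complete reducibility and
Schur--Weyl duality, this map is a linear combination of the maps $\pi\sigma$.
Choose $\sigma$ with $u:=\pi\sigma(s^{\otimes m})\ne0$.

The module generated by $u$ is a quotient of $R_m$, so minimality gives
$u\in S_\lambda$. The module generated by $u\otimes u$ is a quotient of $R_{2m}$,
and the same argument gives
$u\otimes u\in S_{2\lambda}\subseteq S_\lambda\otimes S_\lambda$. By Kostant's
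theorem \cite{Lic82}, a nonzero vector of $S_\lambda$ with this property is a
$G$-translate of a highest weight vector. The highest weight line of $T$ is
spanned by $\bigotimes_j(v_1\wedge\cdots\wedge v_{d_j})$ for a basis $(v_i)$ of
$V$, so $u$ has the required form.
\end{proof}

\begin{prop}\label{prop:M}
A vector bundle $\cV$ on a smooth projective curve $C$ over a field satisfies
\eqref{eq:M} if and only if
\begin{enumerate}
\item every subbundle of $\cV$ has degree at most zero, and
\item there are no nonzero subbundles $\cW_1,\dots,\cW_l$ of degree zero, with
$l\ge1$ and repetitions allowed, such that $\bigotimes_j\det\cW_j\cong\cO_C$.
\end{enumerate}
In that case there is a homomorphism $\beta:\Pic(C)\to\mathbb Q$ with
$\beta(\det\cW)\le-1$ for every nonzero subbundle $\cW\subseteq\cV$ of degree
zero.
\end{prop}

\begin{proof}
A tensor product of determinants of nonzero subbundles embeds in a positive
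tensor power of $\cV$. Thus \eqref{eq:M} implies (1) and (2). Conversely, let $s$
be a nonzero section of $\cV^{\otimes n}$. Apply Proposition~\ref{prop:cov} at
the generic point, and let $\cW_j$ be the subbundle determined by $u_j$. Then
$\pi\sigma(s^{\otimes m})$ is a nonzero section of $\bigotimes_j\det\cW_j$. If
(1) holds, all $\cW_j$ have degree zero and this line bundle is trivial, so (2)
fails.

Assume (1) and (2). A nonzero subbundle of degree zero is a subobject of the
maximal destabilizing subbundle of $\cV$, in the category of semistable bundles
of degree zero. By the Jordan--H\"older theorem, the determinants of these
subbundles form a finite set. By (2), no convex rational combination of them
vanishes in $\Pic(C)\otimes\mathbb Q$. Hence some linear form is negative on all
of them, and we take for $\beta$ a large multiple of it.
\end{proof}

\subsection{Heights over finitely generated fields}\label{ss:heights}

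We use an explicit variant of Moriwaki's heights \cite{Mor00}; see \cite{CM20}
for the general formalism. Let $F_b=\mathbb Q(y_1,\dots,y_b)$. Consider the
measure space $(\Omega_b,\mu)$ consisting of the following absolute values of
$F_b$:
\begin{itemize}
\item the $p$-adic Gauss norm, with mass $1$, for each prime $p$;
\item $\exp(-\ord_G)$, with mass $\mathrm m(G)+\deg G$, for each nonconstant
irreducible element $G\in\mathbb Z[y_1,\dots,y_b]$, taken up to sign;
\item $\exp(\deg)$, with mass $1$;
\item $g\mapsto|g(\theta)|$, for the points $\theta\in(S^1)^b$ with algebraically
independent coordinates, with the Haar probability measure.
\end{itemize}
The product formula $\int\log|g|_v\,d\mu(v)=0$ holds for primes and for
irreducible polynomials, hence for every $g\in F_b^\times$. The archimedean
absolute values have total mass $1$.

\begin{defn}
Let $E$ be a finite extension of $F_b$. For a nonzero vector $a=(a_i)$ with
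entries in $E$, set
\[
h(a)=\frac1{[E:F_b]}\int_{\Omega_b}\sum_{\iota}
\log\max_i|\iota(a_i)|_v\;d\mu(v),
\]
where $\iota$ runs over the $F_b$-embeddings of $E$ into an algebraic closure of
the completion of $F_b$ at $v$. For any vector $a$, set $h^+(a)=h(1,a)$.
\end{defn}

These numbers do not change when $E$ is enlarged, and they have the following
properties.
\begin{enumerate}
\item[(H1)] The function $h$ is invariant under scaling, $0\le h\le h^+$, and
$h(a\otimes a')=h(a)+h(a')$.
\item[(H2)] If every entry of $a'$ is a signed sum of at most $T$ products, each
of at most $l$ entries of $a$, then $h^+(a')\le l\,h^+(a)+\log T$.
\item[(H3)] If $\alpha\in\overline{F_b}$ is a root of an irreducible element
$G\in\mathbb Z[y_1,\dots,y_b,z]$, then
\[
\deg_z(G)\,h^+(\alpha)=\mathrm m(G)+\deg_y(G).
\]
In particular, only finitely many $\alpha$ have bounded degree over $F_b$ and
bounded height.
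\end{enumerate}
Here (H1) follows from the product formula and (H2) from the triangle inequality.
For (H3), apply Gauss's lemma at the non-archimedean absolute values, Jensen's
formula at the archimedean ones, and the product formula to the leading
coefficient of $G$. Weil heights on projective varieties and N\'eron--Tate
heights on abelian varieties are constructed from $h$ as over a number field,
with the same functorial properties (compare \cite[Section~3]{Mor00}).

For the rest of this section, fix a finitely generated field $k$, finite over
$F_b$, and a smooth projective curve $C$ over $k$ with a $k$-point $P_0$. Put
$K=k(C)$ and fix a nonconstant $z\in K$, so that $K$ is finite over
$F_{b+1}=F_b(z)$. From now on $h$ and $h^+$ denote the heights on $K$ defined by
$\Omega_{b+1}$, while $h_k^+$ denotes the height on $\bar k$ defined by
$\Omega_b$.

Let $P\in C$ be a closed point that is not a pole of $z$, and let
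$G\in\mathbb Z[y_1,\dots,y_b,z]$ be the irreducible equation of $z(P)$. Define
\[
w(P)=\frac{[k(P):F_b(z(P))]}{[K:F_{b+1}]}\bigl(\mathrm m(G)+\deg G\bigr).
\]
Put $w(P)=0$ at the poles of $z$, and extend $w$ additively to divisors. By (H3),
\begin{equation}\label{eq:point}
\deg(P)\,h_k^+(z(P))\le[K:F_{b+1}]\,w(P)
\end{equation}
whenever $P$ is not a pole of $z$.

The valuations of $K$ above $\ord_G$ are given by the closed points $P$ lying
over $G$, and the contribution of $P$ to $h(a)$ is $-w(P)\min_i\ord_P(a_i)$. If
$a_1\ne0$, every local contribution to $h(a/a_1)$ is nonnegative. Therefore
\begin{equation}\label{eq:zeros}
\sum_Pw(P)\max_{i:\,a_i\ne0}\ord_P(a_1/a_i)\le h(a).
\end{equation}
In particular, the divisor of zeros of $g\in K^\times$ has weight at most
$h^+(g)$.

\begin{prop}\label{prop:NT}
Fix a homomorphism $\beta:\Pic(C)\to\mathbb Q$. For every effective divisor $Z$
on $C$ and every real $t\ge1$,
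\[
|\beta(Z)|\ll t\deg Z+\frac{w(Z)}t.
\]
\end{prop}

\begin{proof}
By additivity we may assume that $Z=P$ is a closed point, and we may discard the
finitely many poles of $z$. Let $J$ be the Jacobian of $C$. Let $\hat h$ be the
N\'eron--Tate height on $J(\bar k)$ attached to a symmetric ample line bundle,
and put $\|\cdot\|=\hat h^{1/2}$. This is a seminorm. The group $J(k)$ is
finitely generated \cite{LN59}, and by (H3) it has finitely many points of
bounded height. Thus $\|\cdot\|$ is a norm on $J(k)\otimes\mathbb R$, and
$|\beta(a)|\ll\|a\|$ for $a\in J(k)$.

Let $d=\deg P$, and let $P_1,\dots,P_d$ be the geometric points over $P$. Since
$z^*\cO_{\mathbb P^1}(1)$ is ample, functoriality of heights gives
$\|P_i-P_0\|^2\ll h_k^+(z(P))+1$. Consequently
\[
|\beta(P)|\ll d+\sum_{i=1}^d\|P_i-P_0\|
\ll d\sqrt{h_k^+(z(P))+1}
\ll td+\frac{d\,h_k^+(z(P))}t.
\]
We conclude by \eqref{eq:point}.
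\end{proof}

\subsection{A quadratic lower bound}

Fix an effective divisor $B$ on $C$ and a subbundle
$\cV\subseteq\cO_C(B)^{\oplus N}$ of rank $r>0$. Through this embedding, a section
$s$ of $\cV^{\otimes n}(eB)$ is a vector of $N^n$ rational functions, each lying
in $H^0(C,\cO_C((n+e)B))$. In particular $h^+(s)$ is defined.

\begin{prop}\label{prop:lower}
Suppose that $\cV$ satisfies \eqref{eq:M}. Then, for all integers $1\le e\le n$
and every nonzero $s\in H^0(C,\cV^{\otimes n}(eB))$,
\[
n^2\ll e\,\bigl(h^+(s)+n\bigr).
\]
\end{prop}

\begin{proof}
Fix $\beta$ as in Proposition~\ref{prop:M}, and put $\mathsf H=h^+(s)+n$. Apply
Proposition~\ref{prop:cov} to $s$ at the generic point of $C$. We obtain
\[
u=\pi\sigma(s^{\otimes m})=u_1\otimes\cdots\otimes u_l,
\qquad d_1+\cdots+d_l=mn,\qquad 1\le d_j\le r.
\]
In particular $l\ge mn/r$. In the standard basis of
$\bigotimes_j\bigwedge^{d_j}K^N$, each coordinate of $u$ is a signed sum of
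$\prod_jd_j!\le r^{mn}$ products of $m$ coordinates of $s$. By (H1) and (H2),
\begin{equation}\label{eq:hu}
\sum_{j=1}^lh(u_j)=h(u)\le h^+(u)\ll m\mathsf H.
\end{equation}

Let $\cW_j\subseteq\cV$ be the subbundle of rank $d_j$ determined by $u_j$, and
put $a_j=-\deg\cW_j\ge0$. Then $u$ is a nonzero section of the line bundle
$\cO_C(meB)\otimes\bigotimes_j\det\cW_j$. Let $Z$ be its divisor. Taking degrees,
and then applying $\beta$, we get
\begin{align}
\deg Z+\sum_ja_j&=me\deg B,\label{eq:deg}\\
\beta(Z)-\sum_j\beta(\det\cW_j)&=me\,\beta(B).\label{eq:beta}
\end{align}
Let $t\ge1$. We estimate the two terms on the left of \eqref{eq:beta} in turn.

If $g\in K$ is a nonzero coordinate of $u$, then
$Z\le\operatorname{div}(g)+m(n+e)B$. Since $e\le n$, it follows from
\eqref{eq:zeros} and \eqref{eq:hu} that $w(Z)\ll m\mathsf H$.
Proposition~\ref{prop:NT} and \eqref{eq:deg} now give
\begin{equation}\label{eq:Z}
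|\beta(Z)|\ll tme+\frac{m\mathsf H}t.
\end{equation}

Next we claim that, for every $j$,
\begin{equation}\label{eq:W}
1+\beta(\det\cW_j)\ll ta_j+\frac{h(u_j)}t.
\end{equation}
If $a_j=0$, the left side is at most zero by the choice of $\beta$. Suppose that
$a_j\ge1$. The line bundle $\det\cW_j$ is a subbundle of a direct sum of copies
of $\cO_C(d_jB)$. The components of this inclusion are sections of
$\cO_C(d_jB)\otimes(\det\cW_j)^{-1}$ without common zeros, and their ratios are
the ratios of the coordinates of $u_j$. Let $Z_j$ be the divisor of a nonzero
component. Then $w(Z_j)\le h(u_j)$ by \eqref{eq:zeros}, and
$\deg Z_j=d_j\deg B+a_j\ll a_j$. As
$\beta(\det\cW_j)=d_j\beta(B)-\beta(Z_j)$, the claim follows from
Proposition~\ref{prop:NT}.

Summing \eqref{eq:W} over $j$ and using \eqref{eq:hu} and \eqref{eq:deg}, we find
\[
l+\sum_j\beta(\det\cW_j)\ll tme+\frac{m\mathsf H}t.
\]
By \eqref{eq:beta} and \eqref{eq:Z}, the absolute value of
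$\sum_j\beta(\det\cW_j)$ satisfies the same bound, and hence so does $l$.
Dividing by $m$ gives $n\ll te+\mathsf H/t$. It remains to take
$t=(\mathsf H/e)^{1/2}$, which is at least $1$.
\end{proof}

\section{Proofs of the main results}

To apply Proposition~\ref{prop:lower}, we have to produce tensors of small height
from a transcendental leaf.

Let $X$, $\cF$ and $\nu$ be as in Theorem~\ref{thm:alg}. Choose an effective very
ample divisor $H$ not containing $\nu(C)$ such that $\cF(H)$ is generated by
global sections $\xi_1,\dots,\xi_N$. These are regular vector fields on the
affine variety $X\setminus H$. Put $B=\nu^*H$. Evaluation on the $\xi_a$ realizes
$\cV=(\nu^*\cF)^\vee$ as a subbundle of $\cO_C(B)^{\oplus N}$.

All these data, together with a point of $C$, descend to a finitely generated
subfield $k\subset\mathbb C$, and we use the same letters for their models over
$k$. Condition \eqref{eq:M} is insensitive to this change of field. Put $K=k(C)$,
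with the heights of Section~\ref{ss:heights}. The generic point of $C$ defines a
point $x\in X^\circ(K)$.

\begin{thm}\label{thm:wronskian}
Suppose that $d:=\dim Y_x>r$. For every sufficiently large integer $D$, there
exist an integer $n$ and a nonzero section $s\in H^0(C,\cV^{\otimes n}(eB))$,
where $e=D\binom{D+d}d$, such that
\[
eD^{d/r-1}\ll n\qquad\text{and}\qquad h^+(s)\ll n\log n.
\]
\end{thm}

\begin{proof}
Choose generators $g_1,\dots,g_p\in H^0(X,\cO_X(H))$ of the $k$-algebra
$\cO(X\setminus H)$, numbered so that $g_1,\dots,g_d$ are algebraically
independent over $K$ on $Y_x$. Let $f_1,\dots,f_q$ be the monomials of degree at
most $D$ in $g_1,\dots,g_d$. Thus $q=\binom{D+d}d$ and $e=qD$.

The restrictions of the $f_l$ to $\widehat L_x$ are linearly independent over
$K$. Choose a basis $f'_1,\dots,f'_q$ of their $K$-span adapted to the filtration
by order of vanishing on $\widehat L_x$. Let $j_1\le\cdots\le j_q$ be the orders
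of vanishing, and put
\[
n=j_1+\cdots+j_q.
\]
For each $j$, the leading forms of the $f'_i$ with $j_i=j$ are linearly
independent. At most $\binom{j+r}r\le(j+1)^r$ of the $j_i$ are therefore less
than or equal to $j$, so $j_i\ge i^{1/r}-1$. For large $D$ this gives
$q^{1+1/r}\ll n$, whence $eD^{d/r-1}\ll n$. In particular we may assume that
$e\le n$.

We now define $s$. Let $P\in C$ be a closed point, and let $\tau$ be a local
equation of $H$ near $\nu(P)$. Let $\zeta=(\zeta_{i,a})$, for $1\le i\le q$ and
$1\le a\le j_i$, be a family of $n$ sections of $\cF$ near $\nu(P)$. The
functions $\tau^Df_l$ are regular at $\nu(P)$, so the Wronskian
\[
\mathrm{Wr}_\tau(\zeta)=
\det\Bigl(\nu^*\bigl(\zeta_{i,1}\cdots\zeta_{i,j_i}(\tau^Df_l)\bigr)\Bigr)_{1\le i,l\le q}
\]
is regular at $P$.

To compute it as an element of $K$, replace the $f_l$ by the $f'_l$. This
multiplies the determinant by an element of $K^\times$ independent of $P$,
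$\tau$ and $\zeta$. The new $(i,l)$-entry vanishes when $j_l>j_i$. When
$j_l=j_i$, it is $\tau(x)^D$ times the leading form of $f'_l$, evaluated on
$\zeta_{i,1}(x),\dots,\zeta_{i,j_i}(x)$. The matrix is thus block triangular, and
\[
\mathrm{Wr}_\tau(\zeta)=\tau(x)^{qD}\,s\bigl((\zeta_{i,a}(x))_{i,a}\bigr)
\]
for a $K$-multilinear form $s$ on the fiber of $\cF$ at $x$, independent of $P$
and $\tau$. The leading forms in each block are linearly independent, so the
arguments can be chosen to make every diagonal block invertible. Hence $s\ne0$.
Since $\nu^*\cF$ is generated by pullbacks of local sections of $\cF$, the
regularity of all the $\mathrm{Wr}_\tau(\zeta)$ says that
$s\in H^0(C,\cV^{\otimes n}(eB))$.

It remains to bound the height. The coordinates of $s$ are the determinants
$\mathrm{Wr}_1(\zeta)$ with all $\zeta_{i,a}\in\{\xi_1,\dots,\xi_N\}$. Write each
$\xi_a(g_i)$ as a polynomial in $g_1,\dots,g_p$ over $k$. Choose $\delta\ge1$
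bounding the degree and the number of terms of each of these polynomials. Let
$\Sigma\subset K$ be the finite set consisting of their coefficients and of the
functions $\nu^*g_i$.

By the Leibniz rule, $\xi_a$ sends a monomial of degree at most $\Delta$ to a sum
of at most $\delta\Delta$ terms, each of which is one of these coefficients times
a monomial of degree at most $\Delta+\delta$. By induction, an entry in the
$i$-th row of the Wronskian is a sum of at most $(\delta(D+n\delta))^{j_i}$
products, each of at most $D+(\delta+1)j_i$ elements of $\Sigma$. Expanding the
determinant and applying (H2), we obtain
\[
h^+(s)\le\bigl(qD+(\delta+1)n\bigr)h^+(\Sigma)
+n\log\bigl(\delta(D+n\delta)\bigr)+\log q!.
\]
As $qD=e\le n$, the right side is $\ll n\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Suppose that $d=\dim Y_x>r$. Applying Proposition~\ref{prop:lower} to the
sections of Theorem~\ref{thm:wronskian}, we get $n\ll e\log n$. This implies
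$\sqrt n\ll e$, so that $\log n\ll\log D$. Therefore
\[
D^{d/r-1}\ll\frac ne\ll\log D
\]
for all large $D$, which is absurd. Hence $\dim Y_x=r$.

We return to the ground field $\mathbb C$, and let $W\subseteq C\times X$ be the
closure of $Y_x\subseteq X_{\mathbb C(C)}$. It is integral of dimension $r+1$,
and it contains the graph of $\nu$. Its ideal is stable under the local sections
of $\cF$, acting on the second factor. Thus each fiber $W_c$ is an invariant
closed subscheme of $X$ of dimension $r$ containing $\nu(c)$. If
$\nu(c)\in X^\circ$, then $W_c$ contains the leaf through $\nu(c)$, and that leaf
is algebraic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rc}]
We work over $\mathbb C$, and keep the notation $x$, $Y_x$ and $W$ of the
preceding proof. It suffices to show that $Y_x$ is geometrically rationally
connected.

We are free to replace $C$ by a finite cover. Indeed, suppose that the pullback
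of $\cV^{\otimes m}$ to a Galois cover with group $\Gamma$ has a nonzero section.
The product of its conjugates is then a nonzero section of
$\operatorname{Sym}^{|\Gamma|}(\cV^{\otimes m})\subseteq\cV^{\otimes m|\Gamma|}$
on $C$, contrary to \eqref{eq:M}.

The singular locus of $Y_x$ is invariant \cite{Sei67}. By the minimality of
$Y_x$, it does not contain $x$. So $x$ is a smooth point of $Y_x$, and $\cF$
generates the tangent sheaf of $Y_x$ near $x$. Let $W'$ be the normalization of
$W$. The point $x$ extends to a section $\varepsilon:C\to W'$ lifting the graph
of $\nu$. By \cite{Sei66}, the local sections of $\cF$ lift to regular vector
fields on $W'$, and these are vertical over $C$.

Suppose that $Y_x$ is not geometrically rationally connected. Then the base of
its maximal rationally connected fibration has some dimension $a$ with
$1\le a\le r$, and is not uniruled \cite{GHS03}. By assumption it has a good
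minimal model. After a finite base change, semistable reduction \cite{KKMS73}
provides a semistable model $Z\to C$ of this base, with $Z$ smooth and
projective, and a dominant rational map $\varphi:W'\dashrightarrow Z$ over $C$.
By \cite[Theorem~1.1]{Kaw85}, the relative canonical bundle of a fibration of
smooth projective varieties has nonnegative Iitaka dimension if the geometric
generic fiber has a good minimal model. Hence for some $m>0$ there is a nonzero
section $\omega$ of
\[
\omega_{Z/C}^{\otimes m}
\cong\Bigl(\bigwedge\nolimits^a\Omega_{Z/C}(\log)\Bigr)^{\otimes m},
\]
where the logarithmic poles are along the singular fibers.

Let $\zeta'=(\zeta'_1,\dots,\zeta'_{am})$ be local sections of $\cF$. We claim
that the rational function $\varphi^*\omega(\zeta')$ on $W'$ is regular wherever
the $\zeta'_i$ are defined. By normality it is enough to check this at the
generic point of a prime divisor $P$, where $\varphi$ is a morphism. The claim is
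clear if $P$ dominates $C$. Otherwise a local parameter of $C$ pulls back to
$u\varpi^l$, where $\varpi$ is a local equation of $P$, $u$ is a unit and $l>0$.
A vertical vector field $\zeta$ kills this function, so
$\zeta(\varpi)/\varpi=-\zeta(u)/(lu)$ is regular along $P$. Then $\zeta(g)/g$ is
regular along $P$ for every nonzero rational function $g$. Thus $\zeta$ pairs
regularly with $\varphi^*\Omega_{Z/C}(\log)$, and the claim follows.

In particular, $\varphi^*\omega$ is a nonzero tensor on $Y_x$ that is regular at
$x$. Let $j$ be its order of vanishing there. For local sections
$\zeta_1,\dots,\zeta_j$ of $\cF$, the function
\[
\varepsilon^*\bigl(\zeta_1\cdots\zeta_j(\varphi^*\omega(\zeta'))\bigr)
\]
is regular on the open subset of $C$ where it is defined. By the choice of $j$,
it is a nonzero multilinear function of the values of the $\zeta_i$ and
$\zeta'_i$ at $x$. It therefore defines a nonzero section of
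$\cV^{\otimes(j+am)}$, contradicting \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stable}]
By stability, $\cV=(\nu^*\cF)^\vee$ has no subbundle of positive degree, and its
only nonzero subbundle of degree zero is $\cV$ itself. As $\det\cV$ is not
torsion, Proposition~\ref{prop:M} shows that $\cV$ satisfies \eqref{eq:M}, and
Theorem~\ref{thm:alg} applies. If $r=1$, the assumption of Theorem~\ref{thm:rc}
holds trivially, so the general fiber of $W\to C$ is a rational curve. Every
component of every fiber is then rational as well.
\end{proof}

\end{document}
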